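\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{On the deficiency problem for orders close to a half-integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest possible sum of Nevanlinna deficiencies of a meromorphic function of order $\rho$, for all $\rho$ in a neighbourhood of each of the points $1,\frac32,2,\frac52,\dots$. For these orders, the value conjectured by Drasin and Weitsman in 1975 is correct.
\end{abstract}

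\maketitle

\section{The main result}

Let $f$ be a nonconstant meromorphic function in $\C$, with characteristic $T(r,f)$, proximity functions $m(r,w)$, order $\rho(f)$ and lower order $\lambda(f)$. By Nevanlinna's defect relation, the deficiencies
\[
\delta(w,f)=\liminf_{r\to\infty}\frac{m(r,w)}{T(r,f)},\qquad w\in\C\cup\{\infty\},
\]
have sum at most $2$.

The deficiency problem asks: \emph{how large can this sum be when the order of $f$ is prescribed?} In other words, one has to compute
\[
\mathfrak d(\rho):=\sup\Big\{\sum_w\delta(w,f):\rho(f)=\rho\Big\}.
\]
Edrei \cite{Ed73}, using Baernstein's spread relation \cite{Ba73}, showed that $\mathfrak d(\rho)=1$ for $\rho\le\frac12$ and $\mathfrak d(\rho)=2-\sin\pi\rho$ for $\frac12\le\rho\le1$. Classical examples of F.~Nevanlinna give $\mathfrak d(n/2)=2$ for integers $n\ge2$, and Drasin \cite{Dr87} proved that the sum $2$ occurs for no other finite order. His theorem was strengthened by Eremenko \cite{Er93}; see \cite{EZ26} for a recent extension to holomorphic curves. For every $\rho>1$, Drasin and Weitsman \cite{DW75} constructed a function of order $\rho$ with deficiency sum
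\[
\Lambda(\rho):=2-\min\left\{
\frac{2\sin\frac\pi2(2\rho-\lfloor2\rho\rfloor)}{\lfloor2\rho\rfloor+2\sin\frac\pi2(2\rho-\lfloor2\rho\rfloor)},\
\frac{2\cos\frac\pi2(2\rho-\lfloor2\rho\rfloor)}{\lfloor2\rho\rfloor+1}\right\},
\]
and they conjectured that
\begin{equation}\label{eq:DW}
\mathfrak d(\rho)=\Lambda(\rho).
\end{equation}
To our knowledge, $\mathfrak d(\rho)$ has not been determined for any $\rho>1$ with $2\rho\notin\Z$. We prove \eqref{eq:DW} on an open set of orders containing all the points $n/2$.

\begin{theorem}\label{thm:main}
For every integer $n\ge2$ there is $\alpha_n>0$ with the following property. Let $\rho=n/2+\alpha$ with $|\alpha|<\alpha_n$, and let $\lambda(f)\le\rho\le\rho(f)$. Then, for any number of distinct values $w_1,\dots,w_q$,
\begin{equation}\label{eq:main}
\liminf_{r\to\infty}\frac{\sum_jm(r,w_j)}{T(r,f)}\le
\begin{cases}
2-\dfrac{2\sin\pi\alpha}{n+2\sin\pi\alpha},&\alpha\ge0,\\[3mm]
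2-\dfrac{2\sin\pi|\alpha|}{n},&\alpha\le0.
\end{cases}
\end{equation}
In particular, $\mathfrak d(\rho)=\Lambda(\rho)$ whenever $|\rho-n/2|<\alpha_n$.
\end{theorem}

The last assertion follows from \eqref{eq:main} and the known examples, because the right side of \eqref{eq:main} equals $\Lambda(\rho)$ for small $|\alpha|$. The numbers $\alpha_n$ come from a compactness argument and are not explicit. We do not decide \eqref{eq:DW} for the remaining orders.

We begin by passing to limits at P\'olya peaks, following Eremenko and Sodin \cite{ES92,Er93}. The limit is a map into a tree, and we compare it with the energy minimizing maps studied by Gromov and Schoen \cite{GS92} and by Conti, Terracini and Verzini \cite{CTV05}. This reduces the problem to a linear one, to which we apply the Fourier representation used for two values by Miles and Shea \cite{MS73}. Every error is bounded by a quantity that vanishes for the Drasin--Weitsman example. This is why the result is exact and not merely asymptotic as $\alpha\to0$.

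\section{The proof of Theorem \ref{thm:main}}

The case $\alpha=0$ follows from the second main theorem, so let $0<|\alpha|<\frac18$. Put
\[
k=\frac n2,\quad \sigma=\sgn\alpha,\quad \beta=1-\frac{k^2}{\rho^2},\quad A=\frac2{|\beta|},\quad C=\frac n{\sin\pi|\alpha|}+\sigma .
\]
The right side of \eqref{eq:main} is $2-2/(C+1)$. Positive constants $K,c$ and implied constants depend only on $n$. Unless a sequence is under discussion, $o(1)$ tends to $0$ with $\alpha$, uniformly in everything except $n$.

We work on the cylinder $\mathcal Z=\C/2\pi i\Z$, with $z=t+i\theta$, and write
\[
\av F(t)=\frac1{2\pi}\int_0^{2\pi}F(t,\theta)\,d\theta .
\]
In equations in the single variable $t$, a measure on $\mathcal Z$ stands for its projection to the $t$-axis. Pointwise statements are understood almost everywhere.

A \emph{system} is a map $U=(u_0,\dots,u_q)$ with $u_0=0$ and $u_j=\Phi-v_j$, where $\Phi,v_j$ are subharmonic on $\mathcal Z$ and $\max(v_j,v_l)=\Phi$ for all $j\ne l$. Its values lie in the union $X$ of the nonnegative coordinate half-axes $\R_+\mathbf e_j$. We give $X$ the $\ell^1$ distance $d$ and put
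\[
|U|=\sum_ju_j,\qquad b_j(U)=2u_j-|U|,\qquad W=2\Phi-|U|.
\]
By the lemma of Eremenko and Sodin \cite{ES92}, $W$ is subharmonic for every system. Let $\nu=\Delta W/2\pi$. Since $W-b_j(U)=2v_j$, we have
\begin{equation}\label{eq:b}
\Delta b_j(U)\le2\pi\nu\qquad(0\le j\le q).
\end{equation}
Each of our systems comes with a convex increasing function $T$ such that $T''=\Delta\Phi/2\pi$, $T(-\infty)=0$ and $\av u_j\le T$. Then $N:=2T-\av|U|$ satisfies $N''=\nu$ and $N(-\infty)=0$, so it is nonnegative and increasing.

Suppose that \eqref{eq:main} fails. Then $\sum_jm(r,w_j)\ge(2-\varepsilon)T(r,f)$ for all large $r$, with some $0<\varepsilon<2/(C+1)$. Take $T(r,f)$ in the Ahlfors--Shimizu form. By \cite{Ed65} there are P\'olya peaks of order $\rho$, that is, radii $r_m\to\infty$ with
\[
\limsup_{m\to\infty} T(r_me^t,f)/T(r_m,f)\le e^{\rho t}\qquad(t\in\R).
\]
With the chordal distance, consider the nonnegative functions
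\[
-\log\dist\big(f(r_me^z),w_j\big)\big/T(r_m,f),\qquad 1\le j\le q.
\]
Their means are locally bounded by the first main theorem. Their Laplacians are at most $2\pi/T(r_m,f)$ times the pullback of normalized spherical area. The minimum of any two of them tends to $0$ uniformly. By compactness of subharmonic functions, a subsequence converges in $L^1_{\rm loc}$ to a system $U$ with
\begin{equation}\label{eq:system}
T(0)=1,\qquad T(t)\le e^{\rho t},\qquad N\le\varepsilon T\le K|\alpha|T .
\end{equation}
Consequently,
\begin{equation}\label{eq:false}
\av|U|\ge C'N,\qquad\text{where } C':=2/\varepsilon-1>C.
\end{equation}
We will show that this is impossible for small $|\alpha|$.

Call $u$ \emph{twisted} if $u(t,\theta+2\pi)=(-1)^nu(t,\theta)$. Such a function has Fourier coefficients $\hat u_m(t)=\av(ue^{-im\theta})$, $m\in k+\Z$. The Drasin--Weitsman example corresponds to the twisted function
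\[
u_*(t,\theta)=\frac{\pi\rho}{\sin\pi|\alpha|}\,e^{\rho t}\cos(\rho|\theta|-\pi\alpha),\qquad|\theta|\le2\pi .
\]
In $|\theta|<2\pi$ its Laplacian is the measure $2\pi\sigma\rho^2e^{\rho t}dt$ on the line $\theta=0$. Its $k$th coefficient is $\frac12Ae^{\rho t}$, and $\av|u_*|=Ce^{\rho t}$.

We need two weights. Let $\omega(t)=e^{-kt-|t|}$, except that $\omega(t)=1+|t|$ when $n=2$ and $t<0$. For a parameter $0<\gamma<\frac18$ and a function or measure $F$, put
\[
\br F=\int_\R\frac{e^{-\rho t}}{\cosh\gamma t}\,F(t)\,dt .
\]
We repeatedly use that $\br{F(\cdot+s)}\le e^{\rho s+\gamma|s|}\br F$ for $F\ge0$. All brackets below are finite by \eqref{eq:system}.

The first lemma replaces $U$ by a single real function.

\begin{lemma}\label{lem:linear}
For small $|\alpha|$ there are real twisted functions $u,h$ with $|h|\le1$, a positive measure $\mu$ on $\mathcal Z$, and a convex function $M$ such that
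\[
\Delta u=2\pi\sigma h\mu,\qquad M''=\mu,
\]
and the following hold.
\begin{enumerate}
\item[(i)] $0\le\av|U|-\av|u|\le M-N$.
\item[(ii)] $\hat u_k=\frac12Aae^{-ik\phi}$ with continuous real functions $a>0$ and $\phi$, and
\[
a\asymp|\alpha|T,\qquad M\le Ka,\qquad a(t+s)\le Ke^{ks+|s|/4}a(t).
\]
Also, $u\cos k(\theta-\phi(t))\ge0$ wherever $|\cos k(\theta-\phi(t))|\ge1/\sqrt2$.
\item[(iii)] $\br{M-N}\le o(1)\br D$, where
\begin{align*}
D(t):={}&\int_{\mathcal Z}\omega(s-t)\big(1-h(s,\theta)\cos k(\theta-\phi(t))\big)\,d\mu(s,\theta)\\
&+\int_\R\omega(s)\,|M(t+s)-e^{\rho s}a(t)|\,ds+|M(t)-a(t)| .
\end{align*}
\end{enumerate}
\end{lemma}

The quantity $D$ vanishes for $u_*$. The second lemma says that it controls any gain over $u_*$ on a single circle.

\begin{lemma}\label{lem:circle}
For small $|\alpha|$, the function $u$ of Lemma \ref{lem:linear} satisfies
\[
\av|u|\le Ca+KD .
\]
\end{lemma}

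We now deduce the theorem. The lemmas are proved in Sections \ref{sec:linear} and \ref{sec:circle}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put
\[
\tau=\big(1-h\cos k(\theta-\phi(t))\big)\mu\ge0,\qquad E=M-a,\qquad\Xi=\br{|E|}+\br\tau .
\]
The function $\zeta=ae^{-ik\phi}$ solves $\zeta''-k^2\zeta=\beta he^{-ik\theta}\mu$. It is locally Lipschitz and has no zeros, and its derivative has locally bounded variation. Hence
\begin{gather}
a''-k^2a=\beta(M''-\tau)+k^2a\phi'^2,\label{eq:amp}\\
(ka^2\phi')'=\beta ah\sin k(\theta-\phi)\,\mu .\label{eq:phase}
\end{gather}
We have $\sin^2k(\theta-\phi)\,\mu\le2\tau$, and $\int_{-\infty}^ta\,d\mu\le Ka(t)^2$ by (ii). Integrating \eqref{eq:phase} from $-\infty$ and applying the Cauchy--Schwarz inequality gives $a\phi'^2(t)\le K\beta^2\tau((-\infty,t])$. Therefore
\begin{equation}\label{eq:drift}
\br{a\phi'^2}\le K\beta^2\br\tau .
\end{equation}
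Now take brackets in \eqref{eq:amp} and integrate by parts. Since $\rho^2-k^2=\beta\rho^2$, we obtain
\begin{equation}\label{eq:balance}
\rho^2\br E=(1+O(\beta))\br\tau+O(\gamma/|\beta|)\br a .
\end{equation}

We claim that
\begin{equation}\label{eq:DXi}
\br D\le K\Xi .
\end{equation}
For the first term of $D$, use $1-h\cos(x+y)\le2(1-h\cos x)+y^2$ to replace $\phi(t)$ by $\phi(s)$. The resulting integral against $\tau$ has bracket at most $K\br\tau$. By (ii) and the Cauchy--Schwarz inequality, the error is at most
\[
K\int\omega(s-t)|\phi(s)-\phi(t)|^2d\mu
\le K\int_\R(1+|s|)^2e^{-ks-|s|/2}(a\phi'^2)(t+s)\,ds,
\]
to which \eqref{eq:drift} applies.

For the second term of $D$, let $b=a-\beta E/(1-\beta)$. Then \eqref{eq:amp} becomes
\[
b''-\rho^2b=\rho^2(a-b)+\rho^2a\phi'^2-\frac\beta{1-\beta}\,\tau=:F,
\qquad\br{|F|}\le K\Xi .
\]
Since $(b'-\rho b)(t)=\int_{-\infty}^te^{-\rho(t-s)}F(ds)$, we get $\br{|b'-\rho b|}\le K\Xi$. Both $|M-b|$ and $|a-b|$ are at most $K|E|$, so
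\[
\br{|M(\cdot+s)-e^{\rho s}a|}\le K(1+|s|)e^{\rho s+\gamma|s|}\,\Xi .
\]
This is integrable against $\omega$. The third term of $D$ is $|E|$, and \eqref{eq:DXi} follows.

Finally, \eqref{eq:false}, (i) and Lemma \ref{lem:circle} give $C'N\le Ca+KD+M-N$. Thus
\[
E\le-\kappa a+Y,\qquad \kappa:=1-\frac C{C'}>0,\quad Y:=\frac{KD}{C'}+2(M-N)\ge0 .
\]
By (iii) and \eqref{eq:DXi}, $\br Y\le o(1)\Xi$. Since $E\le Y$, we also have $E\le2Y-|E|$. Adding these two bounds for $E$ and using \eqref{eq:balance}, we find
\[
\br{|E|}+\rho^{-2}\br\tau+\big(\kappa-K\gamma/|\beta|\big)\br a\le o(1)\,\Xi .
\]
For $|\alpha|$ below a bound depending only on $n$, the first two terms absorb the right side. Hence $\kappa\le K\gamma/|\beta|$. Letting $\gamma\to0$ gives a contradiction.
\end{proof}

\section{Proof of Lemma \ref{lem:linear}}\label{sec:linear}

A \emph{minimizer} on a domain $\Omega\subset\mathcal Z$ is a map $V\in H^1(\Omega,X)$ minimizing $\sum_j\int|\nabla V_j|^2$ for its boundary values. The local description below is known \cite{GS92,CTV05}. We include the argument because all bounds must be independent of $q$.

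\begin{lemma}\label{lem:replace}
Let $V$ be a minimizer on $\Omega$.
\begin{enumerate}
\item[(a)] $Q=4\sum_j(\partial V_j)^2$ is holomorphic. On every rectangle in the local coordinate $\int\sqrt Q\,dz$, away from the zeros of $Q$,
\[
V=\xi^+\mathbf e_j+\xi^-\mathbf e_l,\qquad j\ne l,\qquad \xi=\operatorname{Re}\int\sqrt Q\,dz+\mathrm{const}.
\]
On compact subsets, $|V|$ and $|Q|^{1/2}$ are bounded by a multiple of $\int_\Omega|V|$ that does not depend on $q$.
\item[(b)] For every system $U$, the function $W+d(U,V)$ is subharmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
Stationarity under changes of the independent variable gives $\bar\partial Q=0$. Almost everywhere at most one gradient $\nabla V_j$ is nonzero. Hence $|Q|=\sum_j|\nabla V_j|^2$, and $V$ is locally Lipschitz.

In the stated coordinate $Q=1$, so $V$ depends only on the real part and has unit speed. Each $V_j$ is harmonic where it is positive, and therefore affine there. It follows that $V$ vanishes for at most one value of the real part. The half-axes on the two sides of this value differ, since otherwise harmonic replacement in a small disc would lower the energy. This proves the formula. In particular $|V|$ is subharmonic, and the bounds follow from the sub-mean-value and Caccioppoli inequalities.

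For (b), observe that $d(x,y)=\max_p(b_p(y)-b_p(x))$ on $X$. Hence
\[
W+d(U,V)=\max_p\big(2v_p+b_p(V)\big).
\]
The individual terms need not be subharmonic. However, on a rectangle as in (a), a term with $p\ne j,l$ is at most $2\Phi-|\xi|$, and $\Phi=\max(v_j,v_l)$. So the maximum equals $\max(2v_j+\xi,\,2v_l-\xi)$, which is subharmonic. Isolated zeros of $Q$ are removable. If $Q\equiv0$, then $V$ is constant and the assertion is clear.
\end{proof}

A system belongs to $W^{1,3/2}_{\rm loc}$, so its restriction to almost every circle $t=\mathrm{const}$ lies in $H^{1/2}$. Moreover, $X$ is a Lipschitz retract of $\R^{q+1}$. Thus, given $t_0$ and $L$, there is a minimizer $V$ with the boundary values of $U$ on some $\Omega=\{|t-t_0|<L'\}$, $L<L'<L+1$. By (b) and the maximum principle,
\begin{equation}\label{eq:compare}
d(U,V)\le\text{the Green potential of $\nu$ in $\Omega$}\le K_L\,\nu(\Omega)+p,
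\end{equation}
where $K_L$ depends only on $L$ and
\[
p(z):=\int_{\mathcal Z}\log^+\frac1{|z-z'|}\,d\nu(z').
\]
By convexity, $\nu(\Omega)\le N(t_0+L+2)$ and $\av p(t)\le KN(t+2)$.

A \emph{model} with phase $\psi\in\R$ is a map equal to
\[
\pi e^{kt}|\cos k(\theta-\psi)|\,\mathbf e_{\iota_j}
\quad\text{for }|k(\theta-\psi)/\pi-j|\le\tfrac12,\quad j\in\Z,
\]
where the labels satisfy $\iota_j\ne\iota_{j+1}$ and $\iota_{j+n}=\iota_j\neq0$. It is a system with $W=0$.

\begin{lemma}\label{lem:rigid}
Let $U_m$ be systems with $T_m(0)=1$ and $N_m\le\varepsilon_mT_m$, where $\varepsilon_m\to0$. Suppose that $\limsup_mT_m(t)\le Ke^{\rho_0t+\eta|t|}$ for all $t$, where $0\le\eta<\rho_0$. Then $\dist(2\rho_0,\Z)\le2\eta$. If $\rho_0=k$ and $\eta=\frac14$, then along a subsequence there are models $U_m^0$ with $d(U_m,U_m^0)\to0$ in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:compare} on slowly expanding cylinders. This gives minimizers $V_m$ with $\av d(U_m,V_m)\to0$ locally uniformly. By Lemma \ref{lem:replace}(a), we may assume that $|V_m|\to v$ and $Q_m\to Q$ locally uniformly, where
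\[
\av v(0)=2,\qquad v+|Q|^{1/2}\le Ke^{\rho_0t+\eta|t|}.
\]
Since $v$ is not constant, $Q\not\equiv0$. The Laurent series of $Q$ contains only terms $e^{lz}$ with $|l-2\rho_0|\le2\eta$, which proves the first assertion.

In the second case, $Q=k^2B^2e^{2kz}$ with $B\ne0$. Locally $v=|\operatorname{Re}Be^{kz}+B'|$. The constant $B'$ is the same throughout the universal cover, and it vanishes because $v\to0$ as $t\to-\infty$. Also $|B|=\pi$, because $\av v(0)=2$. For large $m$, the map $V_m$ stays on one half-axis on each compact connected subset of $\{v>0\}$. Adjacent sectors receive different half-axes by Lemma \ref{lem:replace}(a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
\emph{Step 1: growth.} Let $F_\pm(t)=T(t)e^{-(k\pm1/4)t}$. Apply Lemma \ref{lem:rigid} with $\eta=0$ to normalized translates. It yields $L=L(n)$ such that, for small $|\alpha|$, neither $F_+$ nor $F_-$ attains a positive maximum over an interval of length $2L$ at its midpoint.

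By \eqref{eq:system}, $F_+(+\infty)=0$. Its maximum over $[t-L,\infty)$ is therefore attained in $[t-L,t]$. Likewise $F_-(-\infty)=0$, and its maximum over $(-\infty,t]$ is attained in $[t-L,t]$. Since $T$ is increasing, we conclude that $T>0$ and
\begin{equation}\label{eq:growth}
T(t+s)\le Ke^{ks+|s|/4}\,T(t)\qquad(s,t\in\R).
\end{equation}

\emph{Step 2: a slowly turning model.} By \eqref{eq:growth} and Lemma \ref{lem:rigid}, on each cylinder $|t-t_0|<3$ the system $U$ is within $o(1)T(t_0)$ in $L^1$ of $T(t_0)e^{-kt_0}$ times a model. Take $V$ as in \eqref{eq:compare} with $L=2$. Its distance to this multiple of the model is subharmonic by Lemma \ref{lem:replace}(b), and is thus uniformly $o(1)T(t_0)$ for $|t-t_0|\le1$.

The models attached to consecutive integers $t_0$ are close where they overlap. After renumbering the sectors, they have the same labels, and their phases differ by $o(1)$. Interpolate the phases by a smooth function $\psi(t)$ with $\psi',\psi''=o(1)$, and put
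\[
x=\frac k\pi(\theta-\psi(t)),\qquad
U^0=\pi T(t)|\cos\pi x|\,\mathbf e_{\iota_j}\quad\text{for }|x-j|\le\tfrac12 .
\]
Then \eqref{eq:compare} gives
\begin{equation}\label{eq:model}
d(U,U^0)\le o(1)T+p\quad\text{on }\mathcal Z,\qquad \av p\le K|\alpha|T .
\end{equation}

\emph{Step 3: attaching signs.} Fix a smooth function $0\le\chi\le1$ that equals $1$ on $[-0.6,0.6]$ and vanishes outside $[-0.7,0.7]$. With $\chi_j=\chi(x-j)$, define
\begin{gather*}
u=\sum_{j\in\Z}(-1)^j\chi_ju_{\iota_j},\qquad g=|U|-|u|\ge0,\\
r=\frac1\pi\sum_{j\in\Z}\big|2\nabla\chi_j\cdot\nabla u_{\iota_j}+u_{\iota_j}\Delta\chi_j\big| .
\end{gather*}
Near any point, $u=\pm(u_l-\tilde\chi u_{l'})$, where $l\ne l'$ and $\tilde\chi$ is one of the $\chi_j$. There the functions $u-g$ and $-u-g$ are, in some order,
\[
b_l(U)\qquad\text{and}\qquad\tilde\chi\,b_{l'}(U)+(1-\tilde\chi)\,b_0(U).
\]
So \eqref{eq:b} gives $|\Delta u|\le2\pi\mu$, where
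\begin{align*}
\mu&:=\nu+\frac1{2\pi}\Delta g+r\,dt\,d\theta,\\
M(t)&:=N(t)+\av g(t)+2\pi\int_{-\infty}^t(t-s)\av r(s)\,ds .
\end{align*}
The last integral converges by Step 4. This defines $h$, and it gives $M''=\mu$ and (i).

By \eqref{eq:model}, $\av|u-\pi T\cos\pi x|=o(1)T$. Hence $Aa=(\pi+o(1))T$, and we can choose $\phi=\psi+o(1)$. Also $u=(-1)^ju_{\iota_j}$ for $|x-j|<0.3$. Together with \eqref{eq:growth}, this proves (ii) except for the bound $M\le Ka$.

\emph{Step 4: the size of $g$ and $r$.} Consider
\[
F_j=|U|-u_{\iota_j},\qquad \tilde F_j=|U|-u_{\iota_j}-u_{\iota_{j+1}} .
\]
Both are nonnegative and have the form $-\frac12(b_l(U)+b_{l'}(U))$, so their Laplacians are at least $-2\pi\nu$. They are related to $g$ and $r$ as follows:
\begin{itemize}
\item $g\le F_j$ for $|x-j|\le0.4$;
\item $g\ge\tilde F_j$ for $0\le x-j\le1$, with equality for $0.4\le x-j\le0.6$;
\item $r\le K(F_j+|\nabla F_j|)$ for $0.3\le|x-j|\le0.4$, and $r=0$ off these sets.
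\end{itemize}
Wherever $U$ and $U^0$ lie on different half-axes, $d(U,U^0)=|U|+|U^0|$. So \eqref{eq:model} gives
\[
F_j\le P:=(p-cT)^+\qquad\text{for }|x-j|\le0.45 .
\]
For the same reason, the sets $\{F_j>0,\ |x-j|\le0.45\}$ and $\{\tilde F_j>0,\ 0\le x-j\le1\}$ have area $o(1)$ in any cylinder of length $4$.

Suppose that $F\ge0$ and $\Delta F\ge-2\pi\nu$ in a domain $\Omega$. On compact subsets, the mass of $|\Delta F|$, and hence the $W^{1,3/2}$ norm of $F$, is bounded by a multiple of $\|F\|_{L^1(\Omega)}+\nu(\Omega)$. If $F$ vanishes outside a set of area $o(1)$, H\"older's inequality gains a factor $o(1)$ in the $W^{1,1}$ norm. Apply this to $F_j$ on $0.2<|x-j|<0.45$ and to $\tilde F_j$ on $0.2<x-j<0.8$. With the trace inequality, we obtain
\begin{multline}\label{eq:stray}
\av g(t_0)+\int_{|t-t_0|<1}\av r\,dt\\
\le\av P(t_0)+o(1)\Big(\int_{|t-t_0|<2}\av(P+g)\,dt+\nu(\Omega_{t_0})\Big),
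\end{multline}
where $\Omega_{t_0}=\{|t-t_0|<2,\ \dist(x,\Z)>0.2\}$. The terms containing $P$ and $\nu$ are $O(|\alpha|T(t_0))$, and $\av g\le2T$. Divide by $T(t_0)$, take the essential supremum, and absorb the term containing $g$. The left side of \eqref{eq:stray} is then $O(|\alpha|T(t_0))$, so $M\le K|\alpha|T\le Ka$.

\emph{Step 5: proof of \textup{(iii)}.} Test the definition of $\mu$ against a cutoff equal to $1$ on $\Omega_{t_0}$ and supported in $\{|t-t_0|<3,\ \dist(x,\Z)>0.1\}$. This gives
\begin{equation}\label{eq:offcrest}
\nu(\Omega_{t_0})\le KD(t_0)+K\int_{|t-t_0|<3}\av g\,dt .
\end{equation}
We next show that
\begin{equation}\label{eq:islands}
\av P(t_0)\le K|\alpha|\delta,\qquad\delta:=\int_{-3}^3|N(t_0+s)-e^{\rho s}a(t_0)|\,ds .
\end{equation}
Rescale so that $a(t_0)=1$. Then $\delta\le K$ and $T(t_0)\asymp1/|\alpha|$. Put $\eta=\min(1,\delta^{1/3})$; if $\delta=0$, let $\eta\to0$ in what follows. Testing $N''=\nu$ against a bump function shows that a $t$-interval of length $\eta$ in $[t_0-2,t_0+2]$ carries mass at most $K(\eta+\delta/\eta^2)\le K\eta$. Hence, on the circle $t=t_0$,
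\[
p\le K+p_1,\qquad p_1(z):=\int\log^+\frac\eta{|z-z'|}\,d\nu(z').
\]
Minkowski's inequality gives $\av p_1^2\le K\eta^3\le K\delta$. Since $P\le K|\alpha|p_1^2$ for small $|\alpha|$, we obtain \eqref{eq:islands}.

It follows that $\br{\av P}\le K|\alpha|\br{D+M-N}$. Taking brackets in \eqref{eq:stray} and \eqref{eq:offcrest}, we arrive at
\[
\br{M-N}\le K\br{\av(g+r)}\le o(1)\br{D+M-N},
\]
which proves (iii).
\end{proof}

\section{Proof of Lemma \ref{lem:circle}}\label{sec:circle}

After translating and rescaling, we may work on the circle $t=0$ and assume that $a(0)=1$ and $\phi(0)=0$. Write $D=D(0)$. By Lemma \ref{lem:linear}(ii),
\[
D\le K,\qquad c(1-D)\le cM(0)\le\int\omega\,d\mu\le K,
\]
where we used $M(0)=\int_{t<0}|t|\,d\mu$.

The coefficients of $u$ satisfy $\hat u_m''-m^2\hat u_m=\sigma he^{-im\theta}\mu$ and are $O(Ae^{kt+|t|/4})$. For $|m|\ne k$ this implies $\hat u_m(0)=\sigma\int G_m(t)he^{-im\theta}d\mu$, where
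\[
G_m(t)=-\frac{e^{-|mt|}}{2|m|}\quad(|m|>k),\qquad
G_m(t)=\frac{\sinh m|t|}m\,\mathbf 1_{t<0}\quad(|m|<k),
\]
and $G_0(t)=|t|\mathbf 1_{t<0}$. In this section $x$ denotes the angle on the circle $t=0$. We have
\begin{gather*}
u(0,x)=A\cos kx+V(x),\qquad V(x)=\sigma\int H(t,x-\theta)\,h\,d\mu(t,\theta),\\
H(t,x):=\sum_{m\in k+\Z,\ |m|\ne k}G_m(t)e^{imx}.
\end{gather*}
In the same way, $u_*(0,x)=A\cos kx+V_*(x)$ with $V_*=\sigma\int H(t,\cdot)\rho^2e^{\rho t}dt$.

The kernel $H$ is even in $x$, and $H-k^{-1}e^{-k|t|}\cos kx$ is harmonic apart from logarithmic poles at $\{0\}\times2\pi\Z$. Together with the series, this shows that $\av|H|\le K\omega$. It also shows that, for $t\ne0$ and $x$ at a fixed distance from $2\pi\Z$, the kernel and its derivatives up to order two are $O(\omega)$. Let
\[
J=\{x:|\cos kx|<1/\sqrt2\},\qquad s(x)=\sgn\cos kx .
\]
Two integrations by parts give
\begin{equation}\label{eq:oneray}
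\sigma\int H(t,x)\,d\mu=V_*(x)+O(D)\qquad(x\in J).
\end{equation}
Here the term $|M(0)-1|$ of $D$ accounts for the corner of $H$ at $t=0$.

For $0\le j<n$, put $\theta_j=j\pi/k$ and $x_j=\theta_j+\pi/(2k)$, so that the $x_j$ are the zeros of $\cos kx$. Divide $\mathcal Z$ into the strips
\[
\Sigma_j=\{-\pi/(2k)\le\theta-\theta_j<\pi/(2k)\},
\]
and write $y=\theta-\theta_j$ on $\Sigma_j$. There,
\begin{equation}\label{eq:coercive}
y^2+|h-(-1)^j|\le K(1-h\cos k\theta).
\end{equation}
Rotating by some $\theta_j$ and multiplying $u$ by $(-1)^j$, we may assume that $\int_{\Sigma_j}\omega\,d\mu$ is largest for $j=0$. Set
\begin{gather*}
S=\sum_{j\ge1}\int_{\Sigma_j}\omega\,d\mu,\qquad \mathcal Q(F)=\sum_{p=0}^{n-1}F(x_p)^2,\\
V_1(x)=\sigma\sum_{j\ge1}\int_{\Sigma_j}\big((-1)^jH(t,x-\theta_j)-H(t,x)\big)\,d\mu .
\end{gather*}
The quantity $D$ does not detect how $\mu$ is shared among the lines $\theta=\theta_j$. The next lemma shows that it is best to use only one of them.

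\begin{lemma}\label{lem:gap}
We have $\mathcal Q(V_*+V_1)\le\mathcal Q(V_*)-cS+KD$.
\end{lemma}

\begin{proof}
Group the frequencies as $m=k+l+nr$, with $0\le l<n$ and $r\in\Z$. At the points $x_p-\theta_j$, the terms with $l=0$ cancel in pairs, and we obtain
\[
(-1)^jH(t,x_p-\theta_j)=-\sum_{l=1}^{n-1}\Gamma_l(t)\,e^{i(k+l)x_p}\,e^{-2\pi ilj/n},
\]
where
\[
\Gamma_l=G_{l-k}+\sum_{r\ge0}(-1)^r\big(|G_{k+l+nr}|+|G_{3k-l+nr}|\big).
\]
We have $G_{l-k}\ge0$, and the series is alternating with decreasing terms. Hence $\Gamma_l>0$. Keeping the first two terms of the series also gives $\Gamma_1\ge c\,\omega$.

Let $m_{lj}=\int_{\Sigma_j}\Gamma_l\,d\mu\ge0$. By \eqref{eq:oneray} and orthogonality,
\begin{align*}
\mathcal Q(V_*+V_1)&=n\sum_l\Big|\sum_jm_{lj}e^{-2\pi ilj/n}\Big|^2+O(D),\\
\mathcal Q(V_*)&=n\sum_l\Big(\sum_jm_{lj}\Big)^2+O(D).
\end{align*}
Each summand in the first line is at most the corresponding summand in the second. For $l=1$, the difference is at least
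\[
c\,m_{10}\sum_{j\ge1}m_{1j}\ge c(1-D)S\ge cS-KD .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:circle}]
Define
\[
\mathcal R(F)=\frac1{2\pi}\int_J\big(|A\cos kx+F|-s\,(A\cos kx+F)\big)\,dx,
\]
the integral being taken over one period. Outside $J$ we have $su\ge0$ and $su_*\ge0$. Therefore
\begin{equation}\label{eq:split}
\av|u|-C=\av\big(s(V-V_*)\big)+\mathcal R(V)-\mathcal R(V_*).
\end{equation}

We have $\av(sV)=\sigma\int\Psi h\,d\mu$, where
\[
\Psi(t,\theta)=-\frac2{\pi k}\operatorname{Re}\sum_{l\ge1}\frac{(-1)^lw^{2l+1}}{(2l+1)^2},
\qquad w=e^{-k|t|+ik\theta}.
\]
The sum is $O(|w|^3)$ on the closed unit disc and is analytic there except at $\pm i$. Moreover, $\Psi$ is even in $\theta$ and changes sign under $\theta\mapsto\theta+\pi/k$. By \eqref{eq:coercive},
\[
|h\Psi(t,\theta)-\Psi(t,0)|\le K\omega(t)(1-h\cos k\theta).
\]
Integrating by parts as in \eqref{eq:oneray}, we see that the first term on the right of \eqref{eq:split} is $O(D)$.

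It remains to estimate $\mathcal R(V)$. On each $\Sigma_j$, Taylor's formula gives
\[
\big\|H(t,\cdot-\theta)-H(t,\cdot-\theta_j)+yH_x(t,\cdot-\theta_j)\big\|_{L^1(J)}\le K\omega(t)y^2
\]
for $|y|\le\pi/(8k)$. For larger $|y|$ the same bound follows from $\av|H|\le K\omega$. Thus, by \eqref{eq:oneray} and \eqref{eq:coercive},
\[
\|V-(V_*+V_0+V_1+V_2)\|_{L^1(J)}\le KD,
\]
where
\[
V_0=-\sigma\int_{\Sigma_0}yH_x(t,\cdot)\,d\mu,\qquad
V_2=-\sigma\sum_{j\ge1}(-1)^j\int_{\Sigma_j}yH_x(t,\cdot-\theta_j)\,d\mu .
\]
Consequently $\mathcal R(V)\le\mathcal R(V_*+V_0+V_1+V_2)+KD$. In the norm of $C^1(J)$, the Cauchy--Schwarz inequality gives
\[
\|V_*\|\le K,\quad\|V_0\|\le K\sqrt D,\quad\|V_1\|\le KS,\quad\|V_2\|\le K\sqrt{SD}.
\]

Let $\|F\|,\|F_1\|\le K$. For large $A$, the function $A\cos kx+F$ has exactly one zero in each component of $J$, located at
\[
x_p+(-1)^p\frac{F(x_p)}{Ak}+O(A^{-2}).
\]
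The derivative of $\mathcal R$ at $F$ in the direction $F_1$ is therefore
\[
\frac1{2\pi}\int_J\big(\sgn(A\cos kx+F)-s\big)F_1\,dx
=\frac1{\pi Ak}\sum_pF(x_p)F_1(x_p)+O\Big(\frac{\|F_1\|}{A^2}\Big).
\]
Integrating along the segment from $F$ to $F+F_1$ gives
\begin{equation}\label{eq:quadratic}
\mathcal R(F+F_1)-\mathcal R(F)=\frac{\mathcal Q(F+F_1)-\mathcal Q(F)}{2\pi Ak}+O\Big(\frac{\|F_1\|}{A^2}\Big).
\end{equation}

For $V_0$ we use symmetry instead. The function $V_*$ is even and $V_0$ is odd, so the derivative of $\mathcal R$ at $V_*$ in the direction $V_0$ is exactly zero. Adding $V_0$ moves the zeros by $O(\|V_0\|/A)$, whence
\[
\mathcal R(V_*+V_0)-\mathcal R(V_*)\le K\|V_0\|^2/A\le KD .
\]
Now apply \eqref{eq:quadratic} with $F=V_*+V_0$ and $F_1=V_1+V_2$. By Lemma \ref{lem:gap},
\[
\mathcal R(V)-\mathcal R(V_*)\le KD+\frac{-cS+K\sqrt{SD}+KS/A}{2\pi Ak}.
\]
When $A$ is large, the numerator is at most $KD$. In view of \eqref{eq:split}, this proves the lemma.
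\end{proof}

\end{document}
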